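# Starting self-similar Markov processes from the origin: a necessary and sufficient condition in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for a self-similar Markov process in $\mathbb R^d\setminus\{0\}$ to be started from the origin, assuming only that its direction is irreducible. The process from the origin is unique, and it is the limit of the processes started nearby exactly when there is no arithmetic obstruction. For irreducible Feller processes this answers Lamperti's question about the Feller property at $0$ in every dimension. The one-dimensional integral test remains sufficient for such processes, but it is no longer necessary in the plane.

## 1. Introduction and results

### 1.1 The problem and previous work

Let $E\subset\mathbb R^d\setminus\{0\}$ be a Borel cone. Write $\hat x=x/|x|$ and $\mathbb S=\{\hat x:x\in E\}$. Let $\mathbb D$ be the Skorokhod space of càdlàg paths in $\mathbb R^d$. Fix $\alpha>0$ and put $\delta_c\omega(t)=c\,\omega(c^{-\alpha}t)$.

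A *self-similar Markov process* is a Borel strong Markov family $(\mathbb P_x)_{x\in E}$ on $\mathbb D$ such that $\delta_c$ maps $\mathbb P_x$ to $\mathbb P_{cx}$. As in [CC], we study processes that do not reach the origin: almost surely $X_t\in E$ and $X_{t-}\ne0$ for all $t$.

An *entrance* is a dilation-invariant probability $\mathbb P_0$ on $\mathbb D$ under which $X_0=0$, $X_t\in E$ for all $t>0$, and, for each $t>0$, the conditional law of $X_{t+\cdot}$ given the past is $\mathbb P_{X_t}$. The problem, which goes back to Lamperti [L], is to decide when an entrance exists and when $\mathbb P_x\Rightarrow\mathbb P_0$ as $x\to0$. The best previous results known to me are the following.

* **The half-line.** After [BC, BY], Caballero and Chaumont [CC] characterized convergence by two conditions on the underlying Lévy process: convergence of its overshoots, and a logarithmic moment. The second condition was removed in [CKPR]; see also [BS]. The first is decided by the integral test of Chow [C] and Doney–Maller [DM].
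* **The line.** Dereich, Döring and Kyprianou [DDK] proved the corresponding criterion when the sign is irreducible.
* **Higher dimensions.** Kyprianou, Rivero, Şengül and Yang [KRSY] gave sufficient conditions. These include duality, upward regularity, moment assumptions, and recurrence assumptions on the direction and on the ladder process.

### 1.2 The criterion

Call $X$ *irreducible* if there is a probability $\psi$ on $\mathbb S$ such that $\psi(B)>0$ implies $\mathbb E_x\int_0^\infty 1_B(\hat X_t)\,dt>0$ for every $x$. We take $\psi$ maximal, in the sense of [MT, §4.2]. On the half-line irreducibility is automatic.

Let $L_t=\int_0^t|X_s|^{-\alpha}ds$ be Lamperti's clock. Given $X$, place Poisson *marks* on the time axis with intensity $|X_t|^{-\alpha}dt$. An *$A$-mark* is a mark at which $\hat X\in A$, and $\sigma_A$ is the first one. The direction is *recurrent* if $\psi(A)>0$ implies $\mathbb P_\theta(\sigma_A<\infty)=1$ for $\psi$-a.e. $\theta$.

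The *size* of a path segment of duration $\tau$ is $\max(\sup|X|,\tau^{1/\alpha})$. For a Borel set $A$ and a start at $\theta_0\in\mathbb S$, put
$$\theta_1=\hat X_{\sigma_A},\qquad Y=\log|X_{\sigma_A}|,\qquad W=\log\operatorname{size}(X|_{[0,\sigma_A]}).$$

We call $A$ a *section* if there are $\varepsilon\in(0,1)$, $K<\infty$ and a probability $\varphi$ on $A$ such that, for all $\theta\in A$,
$$\mathbb P_\theta(\sigma_A<\infty)=1,\qquad \mathbb P_\theta(|Y|\le K,\ W\le K,\ \theta_1\in\cdot)\ge\varepsilon\varphi. \tag{1}$$
The directions at successive $A$-marks then have a unique stationary law $\pi$. The section is *balanced* if one can take $\varphi=\pi$. Balanced sections exist whenever the direction is recurrent (Lemma 4).

A section is *arithmetic* if, for some $a>0$ and Borel $g$, we have $Y\equiv g(\theta_0)-g(\theta_1)\pmod a$, $\mathbb P_\pi$-a.s. If such an identity holds in $\mathbb R$, then $Y$ is a *coboundary*. When $\mathbb E_\pi|Y|<\infty$, put
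$$m=\mathbb E_\pi Y,\qquad q_y(z)=z^2\wedge y|z|,\qquad V(y)=1+\mathbb E_\pi q_y(Y).$$

**Condition (H).** $\mathbb E_\pi|Y|<\infty$, and one of the following holds:

* $m>0$ and $\mathbb E_\pi W<\infty$;
* $m=0$, $Y$ is not a coboundary, and $\mathbb E_\pi[W^2/V(W)]<\infty$.

**Theorem 1.** *Let $X$ be irreducible.*

*(a) An entrance exists if and only if the direction is recurrent and some balanced section satisfies (H). In that case every balanced section satisfies (H).*

*(b) There is at most one entrance.*

*(c) Suppose the entrance $\mathbb P_0$ exists, and let $A$ be any section. The set $\mathbb S_A=\{\theta:\mathbb P_\theta(\sigma_A<\infty)=1\}$ has full $\psi$-measure. If $A$ is non-arithmetic, then $\mathbb P_{r\theta}\Rightarrow\mathbb P_0$ in $\mathbb D$ as $r\downarrow0$, for every $\theta\in\mathbb S_A$. If $A$ is arithmetic, these laws have no common limit.*

No Feller property, duality, moment bound or positive recurrence is assumed.

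### 1.3 The Feller property at the origin

Call $X$ *Feller off the origin* if $E\cup\{0\}$ is closed and $x\mapsto\mathbb P_x$ is weakly continuous on $E$. Write $\xi_t=\log|X_t|$. When $\mathbb S$ itself is a section, define a measure on $\{|y|>1\}$ by
$$\Pi(B)=\mathbb E_\pi\sum_{t\le\sigma_{\mathbb S}}1\{\Delta\xi_t\in B\}.$$
In Lamperti time, $\Pi$ is the stationary intensity of large jumps of $\xi$, and $m$ is its stationary drift. We say that there is a *Lévy kernel* if these jumps have a compensator of the form $\Pi_{\hat X_t}(dy)\,dL_t$. Then $\Pi=\int\pi(d\theta)\Pi_\theta$.

**Theorem 2.** *Let $X$ be irreducible and Feller off the origin, and let the support of $\psi$ have nonempty interior in $\mathbb S$. Then $\mathbb S$ is a section.*

*(a) As $x\to0$, $\mathbb P_x$ converges weakly to a law other than that of the zero path if and only if $\mathbb S$ is non-arithmetic and the condition of Theorem 1(a) holds. The limit is $\mathbb P_0$.*

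*In (b)–(d), take $A=\mathbb S$ and assume it is non-arithmetic.*

*(b) This convergence requires $\int_{y>1}y\,\Pi(dy)<\infty$. That condition implies $\int|y|\,\Pi(dy)<\infty$ and $m\ge0$. Under it, convergence holds if $m>0$, or if $m=0$ and*
$$\int_{y>1}\frac{y^2}{1+\int q_y\,d\Pi}\,\Pi(dy)<\infty. \tag{2}$$
*In particular, convergence holds whenever $\int_{y>1}y^2\,\Pi(dy)<\infty$, for example when the paths are continuous.*

*(c) Suppose $m=0$ and there is a Lévy kernel. Then (2) is also necessary if $\mathbb S$ is balanced, or if $\Pi_\theta(y,\infty)\le C\,\Pi_{\theta'}(y,\infty)$ for all $\theta,\theta'$ and $y\ge1$.*

*(d) There is a planar example with $m=0$ in which convergence holds and (2) fails.*

Test (2) is a two-sided form of the Chow–Doney–Maller test. A finite $\mathbb S$ is balanced, so Theorem 2 covers the one-dimensional cases.

Without irreducibility, the equivalence with convergence of overshoots still holds.

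**Theorem 3.** *Let $X$ be Feller off the origin, with a.s. unbounded paths, and put $\zeta_r=\inf\{t:|X_t|>r\}$. Then $\sup_x\mathbb E_x\zeta_1<\infty$. Moreover, $\mathbb P_x$ converges weakly as $x\to0$ if and only if the $\mathbb P_x$-law of $X_{\zeta_1}$ does.*

### 1.4 Method and conventions

Earlier necessary and sufficient conditions rest on ladder processes and Wiener–Hopf factorization. We use a martingale argument instead. Splitting [AN, N] gives a walk whose steps have constant conditional mean and are within bounded distance of i.i.d. variables. Before crossing $0$, this walk makes about $y$ visits to $[-y,0]$ if $m>0$, and about $y^2/V(y)$ visits if $m=0$. The lower bound proves necessity of (H), and the upper bound proves sufficiency.

The gluing of paths in Section 6 follows [CC]. Section 4 uses the idea of Jeulin's lemma, and Section 7 uses Fourier perturbation in the manner of Nagaev and Guivarc'h.

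The letters $c,C$ denote positive constants. We use three elementary facts about $\mathbb D$. The map $(c,\omega)\mapsto\delta_c\omega$ is continuous. We have $\omega(t+\cdot)\to\omega$ as $t\downarrow0$. Finally:

**(F)** If $\omega_j\to\omega$ and $\omega(0)=0$, then putting segments of size tending to $0$ in front of the $\omega_j$ does not change the limit.

Irreducibility is assumed everywhere except in the proof of Theorem 3.

## 2. Sections

Call a segment *$K$-bounded* if its duration is at most $K$ and $|\xi|\le K$ on it. Put
$$U_K(\theta,B)=\mathbb E_\theta\int_0^\infty1\{X|_{[0,t]}\text{ is $K$-bounded},\ \hat X_t\in B\}\,dt.$$
The Markov property and scaling give $U_KU_K\le CU_{K'}$ for a suitable $K'$. On a $K'$-bounded segment, the conditional density of $\sigma_A$ given $X$ is at least $c\,1_A(\hat X_t)$.

Let $\kappa$ be a probability on $\mathbb S$. Let $k_K(\theta,v)$ be a jointly measurable density of the part of $U_K(\theta,\cdot)$ that is absolutely continuous with respect to $\kappa$. Suppose that, for some $a>0$,
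$$\kappa\otimes\kappa\{k_K\ge a\}>15/16. \tag{3}$$
Define
$$A_1=\{\theta:\kappa\{k_K(\theta,\cdot)\ge a\}\ge\tfrac34\},\qquad A_2=\{\theta:\kappa\{k_K(\cdot,\theta)\ge a\}\ge\tfrac34\}.$$
Both sets have $\kappa$-measure greater than $3/4$. For $\theta\in A_1$ and $\theta'\in A_2$,
$$\int k_K(\theta,v)k_K(v,\theta')\,\kappa(dv)\ge a^2/2.$$
Hence there is $K''$ such that, for every Borel $A$,
$$\mathbb P_\theta(|Y|\le K'',\ W\le K'',\ \theta_1\in\cdot)\ge c\,\kappa(\cdot\cap A\cap A_2),\qquad\theta\in A_1. \tag{4}$$

**Lemma 4.**

*(i) If the direction is recurrent, there is a balanced section.*

*(ii) Every section $A$ satisfies $\psi(\mathbb S_A)=1$.*

*(iii) If an entrance exists, the direction is recurrent. Under the entrance, for every section $A$, the $A$-marks accumulate at $0$ and at $\infty$.*

*Proof.* (i) Let $R$ be the kernel of the direction at successive marks. It is recurrent. So it is Harris recurrent on a $\psi$-full absorbing set $\mathbb S'$, with a $\sigma$-finite invariant measure $\pi^*\sim\psi$. The restriction of $\pi^*$ to a set of positive measure is invariant for the chain induced on that set. These are standard facts [MT, Chapters 9–10].

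Let $\kappa$ be the normalized restriction of $\pi^*$ to a set $B\subset\mathbb S'$ of finite positive measure. Irreducibility gives $\lim_Kk_K>0$ a.e., so (3) holds for some $K$ and $a$. By (4), $A=A_1\cap A_2\cap B$ is a balanced section.

(ii) From $A$ there are a.s. infinitely many $A$-marks, so the process spends no time outside $\mathbb S_A$. Irreducibility gives the claim.

(iii) Suppose $\mathbb P_\theta(\sigma_B<\infty)>0$ for all $\theta$. This holds if $\psi(B)>0$, and by (ii) it holds if $B$ is a section. Under $\mathbb P_0$, the infimum of the $B$-marks has a scale-invariant law, so it equals $0$ or $\infty$. If there is no $B$-mark in $(0,1]$, there is a later one with positive conditional probability. Thus the infimum is a.s. $0$. By scaling, the supremum is $\infty$.

In particular $\psi$ is absolutely continuous with respect to the law of $\hat X_1$, which is the law of every $\hat X_t$. Also $\mathbb P_{\hat X_1}(\sigma_B<\infty)=1$ a.s. This proves recurrence. ∎

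## 3. Blocks

Fix a section $A$, not necessarily balanced. A *cycle* is the segment between consecutive $A$-marks. For a start with direction in $A$, time $0$ also begins a cycle. The variables $Y,W,\theta_0,\theta_1$ of a cycle are computed after dilating it to start at radius $1$.

Let $p(\theta,\cdot)\le1$ be a jointly measurable density of $\varepsilon\varphi$ with respect to the measure dominating it in (1). Independently, call each cycle *good* with probability $p(\theta_0,\theta_1)1\{|Y|\le K,W\le K\}$, and *bad* otherwise. This rule commutes with dilations. Given the past, the next cycle is good with probability $\varepsilon$. Given also that it is good, its final direction has law $\varphi$.

A *block* consists of a good cycle and the $J\ge0$ bad cycles preceding the next good one. These bad cycles form its *tail*. For the $n$-th block, dilate the tail to start at radius $1$. Let $\eta_n$ be its final log-radius and $w_n$ its log-size, both being $0$ if the tail is empty. Thus $w_n\ge\eta_n^+$. Let $u_n$ be the final direction of the block, and let $\mathcal F_n$ be generated by the initial state and the first $n$ blocks.

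Each tail starts with direction of law $\varphi$. Hence
$$(\eta_n,w_n,u_n)\text{ is independent of }\mathcal F_{n-1}\text{ and has a fixed law.} \tag{5}$$
Let $R_b$ be the direction kernel of a cycle conditioned to be bad. Then $\pi=\sum_{j\ge0}\varepsilon(1-\varepsilon)^j\varphi R_b^j$. This shows that $u_n\sim\pi$ for $n\ge1$. It also shows that, if $u_0\sim\pi$ and $F\ge0$,
$$\mathbb E\sum_{\text{cycles of block }1}F(\text{cycle})=\varepsilon^{-1}\mathbb E_\pi F(\text{first cycle}). \tag{6}$$
From the second block on, the normalized blocks form a stationary 1-dependent sequence whose law does not depend on the start.

Let $\beta(u)\in[-K,K]$ be the mean of $Y$ for a good cycle from $u$. Set
$$S_n=(\text{log-radius at the end of block }n)+\beta(u_n),\qquad D_n=S_n-S_{n-1}.$$
Then $(S_n,u_n)$ is a Markov chain, translation invariant in its first coordinate. Write $\mathbb P^*_{s,u}$ for the law of the process that starts a block in state $(s,u)$, and put $T_t=\min\{n\ge0:S_n>t\}$. With $b=3K+\alpha^{-1}\log2$,
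$$|D_n-\eta_n|\le b,\qquad |\log\operatorname{size}(\text{block }n)-S_{n-1}-w_n|\le b. \tag{7}$$
If $\mathbb E_\pi|Y|<\infty$, then (5) and (6) give
$$\mathbb E[D_n\mid\mathcal F_{n-1}]=\mathbb E\eta+\pi(\beta)=m/\varepsilon. \tag{8}$$

Call $f:[0,\infty)\to[0,\infty)$ *moderate* if it is nondecreasing, $f(0)=0$, and $f(cy)\le c^2f(y)$ for $c\ge1$. Then $f(x+y)\le4f(x)+4f(y)$. Each $q_y$ is moderate. So is
$$\Psi(y)=y\quad(m>0),\qquad \Psi(y)=y^2/V(y)\quad(m=0),$$
because both $V(y)$ and $y/V(y)$ are nondecreasing.

For $a_j\ge0$ we have $\sum_{j\le J}a_j\le2\max_{j\le J}(J-j+1)^2a_j$. Suppose that, given $a_j$ and $J\ge j$, the variable $J-j$ is dominated by a fixed geometric law. It follows that
$$\mathbb Ef\Big(\sum_{j\le J}a_j\Big)\le C\,\mathbb E\sum_{j\le J}f(a_j), \tag{9}$$
with $C$ independent of the moderate function $f$.

**Lemma 5.** *We have $\mathbb E|\eta|<\infty$ if and only if $\mathbb E_\pi|Y|<\infty$. In that case $1+\mathbb Eq_y(\eta)\asymp V(y)$ uniformly in $y$. For moderate $f$,*
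$$\mathbb E_\pi f(W)<\infty\ \Longrightarrow\ \mathbb Ef(w)<\infty\ \Longrightarrow\ \mathbb E_\varphi f(W)<\infty.$$

*Proof.* Number the cycles of a tail $1,\dots,J$. Then
$$|\eta|\le\sum_{j\le J}|Y_j|,\qquad w\le\sum_{j\le J}(W_j+1/\alpha).$$
By (9) and (6), $\mathbb Ef(|\eta|)\le C\,\mathbb E_\pi f(|Y|)$, and the first implication holds. The second holds because $w\ge W_1$ on $\{J\ge1\}$, while good cycles have $W\le K$.

Put $s_j=Y_1+\dots+Y_j$. Then $\mathbb E[f(|s_j|);J\ge j]=\varepsilon^{-1}\mathbb E[f(|\eta|);J=j]$. Using $|Y_j|\le|s_j|+|s_{j-1}|$ and (6), we obtain $\mathbb E_\pi f(|Y|)\le f(K)+8\,\mathbb Ef(|\eta|)$. Now take $f(z)=z$ and $f=q_y$. ∎

**Lemma 6.** *Let $u_0\sim\pi$ and $a\ge0$. If $D_1=g(u_0)-g(u_1)$ a.s. in $\mathbb R/a\mathbb Z$, then $Y=\tilde g(\theta_0)-\tilde g(\theta_1)$ in $\mathbb R/a\mathbb Z$, $\mathbb P_\pi$-a.s., where $\tilde g=g+\beta$.*

*Proof.* Let $d_0,\dots,d_J$ be the values of $Y-\tilde g(\theta_0)+\tilde g(\theta_1)$ on the cycles of the block. Their sum vanishes. Given $J\ge j$, the event $J=j$ has probability $\varepsilon$ and is independent of $d_0,\dots,d_j$. So every partial sum vanishes, and hence so does every $d_j$. Apply (6). ∎

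Let (H′) be condition (H) with the law of $w$ in place of the $\mathbb P_\pi$-law of $W$.

**Proposition 7.** *For any section, an entrance exists if and only if (H′) holds. It is then unique.*

By Lemma 5, (H) implies (H′), and the two are equivalent for balanced sections. So Proposition 7 and Lemma 4 prove Theorem 1(a) and (b). We prove the proposition in Sections 4–6.

## 4. Necessity

Let $\mathbb P_0$ be any entrance. By Lemma 4 there are infinitely many good cycles. The infimum of their starting times is finite and has a scale-invariant law, so it is $0$. The path is therefore a doubly infinite sequence of blocks, and $S\to-\infty$ backwards. The supremum of $S$ has a translation-invariant law, so it is $+\infty$.

Let $\tau(t)$ be the starting time of the first block that starts with $S>t$. By scaling, the law $\rho'$ of $(S-t,u)$ at that time does not depend on $t$. Writing $\rho'_t$ for its translate by $t$, we have:
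$$\text{the process after }\tau(t)\text{ has law }\mathbb P^*_{\rho'_t}. \tag{10}$$
To see this, apply the strong Markov property to the chain of blocks that start after time $a>0$, and let $a\downarrow0$.

**The phase.** Suppose $Y=g(\theta_0)-g(\theta_1)$ in $\mathbb R/a\mathbb Z$, $\mathbb P_\pi$-a.s., where $a\ge0$. By (6), $\xi+g(\hat X)$ is eventually constant along the $A$-marks. Call its value $\Gamma$. The dilation $\delta_c$ adds $\log c$ to $\Gamma$, so the law of $\Gamma$ is translation invariant. This is impossible for $a=0$, so $Y$ is not a coboundary. For $a>0$, $\Gamma$ is uniform.

**A counting principle.** Among the blocks before $\tau(0)$, let $N(y)$ count those that start with $S\ge-y$. Let $\mathcal N$ count those for which $S_{n-1}+w_n\ge0$. By (7), the latter blocks have size at least $e^{-b}$. Since $X_{0+}=0$, we have $\mathcal N<\infty$ a.s.

By (5), the compensator of $\mathcal N$ is $\Lambda=\int N(y)\,\mathbb P(w\in dy)$. Start counting at $\tau(-k)$, stop at the $(j+1)$-st success, and let $k\to\infty$. This gives $\mathbb E_0[\Lambda;\mathcal N\le j]\le j+1$. Choose $j$ with $\mathbb P_0(\mathcal N>j)\le1/8$. By Fubini's theorem, for locally bounded $h\ge0$,
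$$\mathbb P_0(N(y)\ge h(y))\ge\tfrac14\ \text{ for all large }y\quad\Longrightarrow\quad\mathbb Eh(w)<\infty. \tag{11}$$

**The first moment.** Choose $r$ with $\rho'((0,r]\times A)\ge1/2$, and let $n=\lfloor y/r\rfloor$. At each of the levels $-r,\dots,-nr$, the overshoot is at most $r$ with probability at least $1/2$. So with probability at least $1/3$ this happens at $n/4$ or more of these levels. Different such levels contribute different blocks to $N(y)$. Thus (11) gives $\mathbb Ew<\infty$.

The stationary mean of $D_n$ therefore exists in $[-\infty,\infty)$. If it were negative, the ergodic theorem would contradict $\sup S=\infty$. Hence $\mathbb E|\eta|<\infty$, $\mathbb E_\pi|Y|<\infty$ and $m\ge0$.

**The case $m=0$.** Now $S$ is a martingale. Let $\chi(z)=z^2$ for $|z|\le y$, and $\chi(z)=2y|z|-y^2$ otherwise. This function is convex, and
$$\chi(s+z)-\chi(s)-\chi'(s)z\le4q_y(z).$$
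By (7) and Lemma 5, $\mathbb E[q_y(D_n)\mid\mathcal F_{n-1}]\le CV(y)$. Doob's inequality gives, from every starting state,
$$\mathbb P\Big(\max_{k\le n}|S_k-S_0|\ge y/4\Big)\le CnV(y)/y^2.$$
For large $y$, the first passage above $-y/2$ lands in $(-y/2,-y/4]$ with probability at least $1/2$. With conditional probability at least $1/2$, the walk then stays in $(-y,0)$ for $\lfloor c\Psi(y)\rfloor$ further steps. By (11), $\mathbb E\Psi(w)<\infty$. This proves (H′).

## 5. The upper occupation bound

Assume (H′) in this section and the next.

First, $T_t<\infty$ a.s. if $m>0$, by the ergodic theorem. If $m=0$, we use Atkinson's theorem [A]: the partial sums $\Sigma_n$ of a stationary ergodic integrable sequence of mean zero satisfy $\liminf|\Sigma_n|=0$. Thus $S$ visits some bounded interval infinitely often, and $T_t<\infty$ follows from the next lemma by translation.

**Lemma 8.** *Let $N(y)=\#\{0\le n<T_0:S_n\ge-y\}$. From every starting state and for all $y\ge0$,*
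$$\mathbb EN(y)\le G(y):=C(1+\Psi(y)).$$

*Proof.* It suffices to treat large $y$. Put $f(s)=((s\wedge y)+2y)^+$, so $0\le f\le3y$. From a point $s<-2y$, neither $f$ nor $f^2$ can decrease.

Suppose $m>0$. For $s\in[-2y,0]$ we have $f(s+z)-f(s)\ge z\wedge y$. By (7) and (8), $\mathbb E[D_n\wedge y\mid\mathcal F_{n-1}]\ge m/(2\varepsilon)$ for large $y$. Summing up to $T_0$ gives $\mathbb EN(y)\le6\varepsilon y/m$.

Suppose $m=0$. For $s\in[-2y,0]$ and $p=s+2y$,
$$\tfrac12f(s+z)^2-\tfrac12f(s)^2\ge pz+\frac p{4y}q_y(z)-2pz\,1\{z>y\}.$$
Indeed, for $-p\le z\le y$ the left side is $pz+z^2/2$. For $z<-p$ it is $-p^2/2$, while the right side is at most $-3p^2/4$. For $z>y$ the left side is nonnegative and the right side is nonpositive. So the conditional drift of $f(S)^2/2$ from $(s,u)$ is at least
$$\frac p{4y}\Big(\mathbb E[q_y(D_1)\mid u_0=u]-8y\,\mathbb E[D_1;D_1>y\mid u_0=u]\Big). \tag{12}$$

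Since $D_1\le w_1+b$ and $y/V(y)$ is nondecreasing,
$$y\,\mathbb E[D_1;D_1>y\mid u_0]\le V(y)\,\mathbb E[\Psi(w+b);w+b>y]=o(V(y)).$$

Suppose $\eta$ is unbounded. For $y\ge1$, the first expectation in (12) is at least both $\mathbb P(|\eta|>b+1)>0$ and $\frac14\mathbb Eq_y(\eta)-b^2$. By Lemma 5 it is therefore at least $cV(y)$. For large $y$, the drift is thus nonnegative on $(-\infty,0]$ and at least $cV(y)$ on $[-y,0]$. Summing gives $\mathbb EN(y)\le Cy^2/V(y)$.

Suppose instead that $\eta$ is bounded. Then $V$ is bounded and $|D_n|\le b'$ for some $b'$. Let $v(u)=\mathbb E[D_1^2\mid u_0=u]$. For $y\ge b'$, (12) gives
$$\mathbb E\sum_{n<T_0}1\{S_n\ge-y\}\,v(u_n)\le18y^2.$$
If $n<T_0$ and $S_n\ge-y$, then $n+1<T_{b'}$ and $S_{n+1}\ge-y-b'$. Translating the last bound and using (5), we get $\pi(v)\,\mathbb EN(y)\le18(y+2b')^2$. Finally, $\pi(v)>0$ by Lemma 6, because $Y$ is not a coboundary. ∎

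**Lemma 9.** *Uniformly over starting states with $S_0\le0$, the following are tight: the size of the concatenation of the first $T_0$ blocks, the overshoot $S_{T_0}$, and the undershoot $-S_{T_0-1}$.*

*Proof.* By (7), the $\alpha$-th power of that size is at most $e^{\alpha b}\Xi$, where $\Xi=\sum_{n<T_0}e^{\alpha(S_n+w_{n+1})}$. Let $\tilde w$ be the sum of $w$ and an independent exponential variable of rate $\alpha$. For $r\ge0$, (5) and Lemma 8 give
$$\mathbb P(\Xi>e^{\alpha r})\le\mathbb E\sum_{n<T_0}\big(1\wedge e^{\alpha(S_n+w_{n+1}-r)}\big)=\int_{z\ge r}\mathbb EN(z-r)\,\mathbb P(\tilde w\in dz)\le\mathbb E[G(\tilde w);\tilde w\ge r].$$
This tends to $0$ as $r\to\infty$, which controls the size and the overshoot. In the same way,
$$\mathbb P(S_{T_0-1}<-y)\le\mathbb E[G(w+b);w+b>y]\longrightarrow0.\qquad∎$$

## 6. Existence and uniqueness

The overshoots $O_t=(S_{T_t}-t,u_{T_t})$, $t\ge0$, form a homogeneous Markov process on $(0,\infty)\times A$. Put $\ell=ds\otimes\pi$.

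**Lemma 10.** *The process $O$ has exactly one stationary law $\rho$, and $\rho\ll\ell$.*

*Proof.* Start from $S_0=0$. For a Borel set $B$ and an integer $k\ge0$, Lemma 9 gives
$$\int_k^{k+1}\mathbb P(O_t\in B)\,dt\le o(1)+\mathbb E\sum_{n<T_{k+1}}1\{S_n\ge k-y\}\int_{\mathbb R}1_B(S_{n+1}-t,u_{n+1})\,dt,$$
where $o(1)\to0$ as $y\to\infty$, uniformly in $k$ and $B$. By (5) and Lemma 8, the expectation is at most $G(y+1)\,\ell(B)$.

So the averages $k^{-1}\int_0^k\mathbb P(O_t\in\cdot)\,dt$ have uniformly integrable densities with respect to $\ell$. They are also tight in the first coordinate. By the Dunford–Pettis theorem, a subsequence converges weakly in $L^1(\ell)$. The limit is a stationary probability.

For uniqueness, let $F$ be bounded and measurable, and consider $\limsup_k k^{-1}\int_0^kF(O_t)\,dt$. This variable is unchanged by translating $S$ or deleting finitely many blocks. By stationarity and 1-dependence of the normalized blocks, it is a.s. a constant that does not depend on the start. By Birkhoff's theorem, this constant equals $\rho(F)$ for every stationary law $\rho$. ∎

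**Gluing.** Let $\rho_t$ be $\rho$ translated by $t$. By Lemma 10 and Kolmogorov's extension theorem, there are sequences of blocks $X^{(k)}$, $k\ge0$, with laws $\mathbb P^*_{\rho_{-k}}$, such that $X^{(k)}$ is obtained from $X^{(k+1)}$ by deleting its first $T_{-k}$ blocks.

For $j>k$, consider the segment deleted from $X^{(j)}$ to obtain $X^{(k)}$. By Lemma 9 and scaling, $e^k$ times its size is tight, uniformly in $j$ and $k$. As $j\to\infty$, its duration and size therefore increase to finite limits $\tau_k$ and $z_k$. These decrease to $0$ as $k\to\infty$. Also $\tau_k>0$ a.s., because the initial radius of $X^{(j)}$ tends to $0$ in probability. Hence
$$X_0=0,\qquad X_{\tau_k+t}=X^{(k)}_t$$
defines a càdlàg path that lies in $E$ at all positive times. Call its law $\mathbb P_0$.

For every real $t$, the process after the first passage of $S$ above $t$ has law $\mathbb P^*_{\rho_t}$. Therefore
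$$\mathbb P^*_{\rho_t}\Rightarrow\mathbb P_0\qquad(t\to-\infty). \tag{13}$$
Since $\delta_c$ maps $\mathbb P^*_{\rho_t}$ to $\mathbb P^*_{\rho_{t+\log c}}$, the law $\mathbb P_0$ is dilation invariant.

**The Markov property.** Let $\tau_k'$ be the time at which $X$ completes the first cycle of $X^{(k)}$. In every $X^{(j)}$ with $j\ge k$, this is the first good cycle that starts with $S>-k$. Its index is a stopping time for the sequence of cycles with their labels. Letting $j\to\infty$, we see that, given everything up to $\tau'_k$, the future has law $\mathbb P_{X_{\tau'_k}}$.

Now fix $t>0$. Apply the Markov property of $(\mathbb P_x)$ on $\{\tau_k'<t\}$, and use $\tau'_k\downarrow0$. This shows that $\mathbb P_0$ is an entrance.

**Uniqueness.** For any entrance, (10) shows that $\rho'$ is stationary for $O$. So $\rho'=\rho$. Since $\tau(t)\to0$ as $t\to-\infty$, that entrance is the limit in (13). This completes the proof of Proposition 7. ∎

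## 7. Convergence

Assume that the entrance exists. Let $H_t$ be the kernel giving the law of $(S_{T_t},u_{T_t})$, and let $\|\cdot\|$ be the total variation norm.

**Lemma 11.** *If $A$ is non-arithmetic and $\mu\ll\ell$ is a probability, then $\|\mu H_t-\rho_t\|\to0$ as $t\to\infty$.*

*Proof.* The measure $\ell$ on $\mathbb R\times A$ is invariant for the block chain. So its transition operator $\mathsf P$ acts on densities in $L^1(\ell)$. Put $M=(I+\mathsf P)/2$. We claim that
$$\|fM^n\|_1\to0\quad\text{whenever }\int f\,d\ell=0. \tag{14}$$

If $u_0\sim\pi$, then $(u_0,u_1)\sim\pi\otimes\pi$. The Fourier transform in $s$ therefore turns $\mathsf P$ into the operators
$$\mathsf P_\lambda h(u')=\int h(u)\,\mathbb E[e^{i\lambda D_1}\mid u_0=u,u_1=u']\,\pi(du)$$
on $L^2(\pi)$. They are Hilbert–Schmidt contractions, and they are norm continuous in $\lambda$.

Suppose $(I+\mathsf P_\lambda)/2$ has spectral radius $1$. Then $1$ is in the spectrum of the compact operator $\mathsf P_\lambda$, so $\mathsf P_\lambda h=h$ for some $h\ne0$. Since $|h|\le\pi(|h|)$ a.e., we may take $|h|=1$. Equality in the triangle inequality then gives $e^{i\lambda D_1}=h(u_1)/h(u_0)$ a.s. By Lemma 6 this forces $\lambda=0$. Hence the powers of $(I+\mathsf P_\lambda)/2$ decay exponentially, uniformly on compact subsets of $\mathbb R\setminus\{0\}$.

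Take $f(s,u)=f_1(s)f_2(u)$, where $f_2$ is bounded and the Fourier transform of $f_1$ lies in $C_c^\infty(\mathbb R\setminus\{0\})$. By Plancherel's theorem, $\|fM^n\|_2$ decays exponentially. So does the $L^1$ norm of $fM^n$ on $\{|s|\le n^2\}$. Its $L^1$ norm on the complement is $O(1/n)$, because $\mathbb E[|D_1|\mid u_0]$ is bounded. Thus (14) holds for such $f$.

These functions span a dense subspace of $\mathcal Z=\{f:\int f(s,u)\,ds=0\text{ for a.e. }u\}$, so (14) holds on $\mathcal Z$. If $\int f\,d\ell=0$, then $f\mathsf P^j\in\mathcal Z$ for $j\ge1$, by (5). Hence $fM^k$ is within $2^{-k}\|f\|_1$ of $\mathcal Z$. This proves (14).

Finally, $\rho H_t=\rho_t$ for $t\ge0$, so
$$\|\mu H_t-\rho_t\|\le2\mathbb P^*_\mu(T_t<n)+2\mathbb P^*_\rho(T_t<n)+\|(\mu-\rho)M^n\|.$$
Let $t\to\infty$ and then $n\to\infty$. ∎

**Proposition 12.** *Let $A$ be non-arithmetic, let $r_j\to0$, and let $v_j\in\mathbb S_A$. Suppose that, under $\mathbb P_{v_j}$, the segment preceding the first good cycle has tight size and tight final log-radius. Then $\mathbb P_{r_jv_j}\Rightarrow\mathbb P_0$.*

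*Proof.* Let $U$ be an independent uniform variable on $[0,a]$. Let $\mu_{y,u}$ be the law of $(y+U,u)$, and put $e_t(y,u)=\|\mu_{y,u}H_t-\rho_t\|$. Since $\mu_{y,u}\mathsf P\ll\ell$, Lemma 11 gives $e_t(y,u)\to0$ for every $(y,u)$. The function $e_t(\cdot,u)$ is $(2/a)$-Lipschitz. Dominated convergence therefore gives
$$\int\sup_{|y|\le r}e_t(y,u)\,\pi(du)\to0\qquad\text{for every }r.$$

Under $\mathbb P_{v_j}$, the variables $S_0$ and $S_1$ are tight, and $u_1\sim\pi$. Now start the process from $e^Ur_jv_j$. By scaling and the last display, for fixed $k$ and $a$, the state at $T_{-k}$ converges to $\rho_{-k}$ in total variation as $j\to\infty$.

Choose $k_j\to\infty$ and $a_j\to0$ sufficiently slowly. By (13), the process after block $T_{-k_j}$ converges in law to $\mathbb P_0$. By the hypothesis and Lemma 9, the preceding segment has size tending to $0$ in probability. By (F), the whole process converges in law to $\mathbb P_0$. Applying $\delta_{e^{-U}}$ does not change the limit, and it produces the law $\mathbb P_{r_jv_j}$. ∎

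Taking $v_j$ constant proves the non-arithmetic part of Theorem 1(c).

**The arithmetic case.** Let $\Gamma\in\mathbb R/a\mathbb Z$ be the uniform phase from Section 4. By the zero–one law for the Poisson marks given $X$, it is a.s. a function of $X$.

Suppose that $\mathbb P_{r\theta}\Rightarrow\mathbb Q$ for every $\theta\in\mathbb S_A$. Let $F$ be bounded and continuous on $\mathbb D$, and fix $t>0$. By self-similarity,
$$\mathbb E_0|F(\delta_cX)-F(\delta_c(X_{t+\cdot}))|=\mathbb E_0|F(X)-F(X_{c^\alpha t+\cdot})|\to0\qquad(c\to0).$$
Since $\hat X_t\in\mathbb S_A$ a.s., the Markov property gives
$$\mathbb E_0[Z\,F(\delta_cX)]\to\mathbb E_0[Z]\,\mathbb Q(F)$$
for every bounded function $Z$ of $X|_{[0,t]}$. By approximation in $L^1$, this holds for every bounded function $Z$ of $X$.

Take $Z=1_B(\Gamma)$ and $c=e^{-ka}$. The left side then equals $\mathbb E_0[1_B(\Gamma)F(X)]$ for every integer $k$. So $\Gamma$ is independent of $X$, a contradiction. Theorem 1 is proved. ∎

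## 8. Feller processes

### Proof of Theorem 2(a)–(c)

Write $\sigma=\sigma_{\mathbb S}$. Put $\gamma_0=0$ and $\gamma_{i+1}=\inf\{t>\gamma_i:|\xi_t-\xi_{\gamma_i}|>1/2\}$. The family $(\mathbb P_\theta)_{\theta\in\mathbb S}$ is compact, so there is $t_0>0$ with $\mathbb P_\theta(\gamma_1>t_0)\ge1/2$ for all $\theta$. Consequently
$$c_0:=\inf_\theta\mathbb P_\theta(\sigma<\gamma_1)>0. \tag{15}$$
In particular, $\sigma<\infty$ a.s.

**The set $\mathbb S$ is a section.** Realize $\sigma$ as the time at which $L$ reaches an independent exponential variable. Then $\sigma$, $X_\sigma$ and $\sup_{t\le\sigma}|\xi_t|$ are a.s. continuous functionals of the path. So their laws are tight uniformly in $\theta$, and the direction kernel $R$ is Feller. It is aperiodic because $R(\theta,\cdot)\gg\psi$.

For an aperiodic, $\psi$-irreducible Feller chain whose measure $\psi$ has support with nonempty interior, compact sets are small [MT, Proposition 6.2.8 and Theorem 5.5.7]. Thus there are $n$, $a>0$ and a probability $\kappa$ with $R^n(\theta,\cdot)\ge a\kappa$ for all $\theta$.

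Choose $K$ so that, from every $\theta$, the path up to the $n$-th mark is $K$-bounded with probability at least $1-a/64$. Then $e^{\alpha K}U_K(\theta,B)\ge a\kappa(B)-a/64$ for all $B$. Hence
$$\kappa\{k_K(\theta,\cdot)<ae^{-\alpha K}/2\}\le1/32\qquad\text{for every }\theta.$$
So (3) and (4) hold with $A_1=\mathbb S$, and $\mathbb S$ is a section.

**Part (a).** The number of cycles preceding the first good one is geometric, and the pairs $(Y,W)$ are uniformly tight. So the tightness hypothesis of Proposition 12 holds for every sequence of directions. This proves sufficiency.

Conversely, suppose $\mathbb P_x\Rightarrow\mathbb Q$, where $\mathbb Q$ is not the law of the zero path. Then $\mathbb Q$ is dilation invariant, so it has no fixed discontinuities. Let $F$ be bounded and continuous on $\mathbb D$, let $h\in C_c(\mathbb R^d\setminus\{0\})$, and let $Z$ be a bounded continuous function of finitely many values of $X$ on $[0,t]$. Pass to the limit in
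$$\mathbb E_x[Z\,h(X_t)F(X_{t+\cdot})]=\mathbb E_x[Z\,h(X_t)\,\mathbb E_{X_t}F].$$
Under $\mathbb Q$, on $\{X_t\ne0\}$, the future therefore has conditional law $\mathbb P_{X_t}$.

The events $\{X_t\ne0\}$, $t>0$, thus increase a.s. and all have the same positive probability. So they coincide a.s. Conditioning on this event gives an entrance. By Theorem 1(c), $\mathbb S$ is non-arithmetic.

**Part (b).** Let $J=\#\{i\ge1:\gamma_i\le\sigma\}$. By (15), given the past at $\gamma_i\le\sigma$, the variable $J-i$ is dominated by a fixed geometric law. Every jump with $|\Delta\xi|>1$ occurs at some $\gamma_i$, and
$$\sup_{t\le\sigma}|\xi_t|\le2(J+1)+\sum_{t\le\sigma}|\Delta\xi_t|\,1\{|\Delta\xi_t|>1\}.$$
The same bound holds for $\sup\xi$ with only the upward jumps in the sum. Also $W\le\sup_{t\le\sigma}\xi_t+\alpha^{-1}\log^+L_\sigma$, and $L_\sigma$ is exponential. So (9) gives, for moderate $f$,
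$$\mathbb E_\pi f(|Y|)\le Cf(1)+C\!\int f(|y|)\,\Pi(dy),\qquad \mathbb E_\pi f(W)\le Cf(1)+C\!\int_{y>1}f\,d\Pi. \tag{16}$$
In the other direction, two applications of (15) and the strong Markov property give, for $z\ge1$,
$$\Pi(|y|>z)\le c_0^{-1}\,\mathbb P_\pi\Big(\sup_{t\le\sigma}|\xi_t|>z/2\Big)\le c_0^{-2}\,\mathbb P_\pi(2|Y|+1\ge z).$$
Thus $\mathbb E_\pi|Y|<\infty$ if and only if $\int|y|\,\Pi(dy)<\infty$, and in that case $V(y)\asymp1+\int q_y\,d\Pi$. Proposition 7 now gives the stated necessity.

Suppose $\int_{y>1}y\,\Pi(dy)<\infty$. By (16), $\mathbb E_\pi W<\infty$, so $\mathbb E_\pi Y\in[-\infty,\infty)$. If this mean were negative, the radius at the $n$-th mark would decay exponentially, while the $n$-th cycle would have $W=o(n)$. The durations of the cycles would then be summable, which is impossible. So $\mathbb E_\pi|Y|<\infty$ and $m\ge0$.

Non-arithmeticity rules out a coboundary. Hence, by (16), each of the sufficient conditions in (b) implies (H) for $\mathbb S$, and so (H′). Apply Proposition 7 and part (a).

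**Part (c).** For $z\ge1$, the compensation formula and (1) give
$$\mathbb E_\varphi\sum_{t\le\sigma}1\{|\xi_{t-}|\le K,\ \Delta\xi_t>z\}=\mathbb E_\varphi[\Pi_{\theta_1}(z,\infty);|Y|\le K]\ge\varepsilon\int\Pi_\theta(z,\infty)\,\varphi(d\theta).$$
Under either hypothesis, the right side is at least $c\,\Pi(z,\infty)$. By (15), the left side is at most $c_0^{-1}\mathbb P_\varphi(W>z-K)$. If an entrance exists, then $\mathbb E_\varphi\Psi(W)<\infty$ by Proposition 7 and Lemma 5. This gives (2). ∎

### Proof of Theorem 3

By compactness and lower semicontinuity, there is $t_1$ such that $\mathbb P_\theta(\sup_{t<t_1}|X_t|^\alpha>4)>1/2$ for all $\theta\in\mathbb S$.

Run the process in stages. A stage starting from $x$ ends when $|X|^\alpha$ first exceeds $4|x|^\alpha$, or after time $t_1|x|^\alpha$, whichever comes first. The stages cannot accumulate in finite time, because left limits are finite and nonzero.

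In a stage starting from $|x|\le1$, the quantity $|X|^\alpha\wedge4$ increases in mean by at least $|x|^\alpha$. The stage lasts at most $t_1|x|^\alpha$. Summing until a stage ends outside the unit ball gives $\mathbb E_x\zeta_1\le4t_1$. By scaling,
$$\sup_x\mathbb E_x\zeta_r\le4t_1r^\alpha. \tag{17}$$

For any law on unbounded paths, the functional $X_{\zeta_r}$ is a.s. continuous for Lebesgue-a.e. $r$ [JS, §VI.2].

Suppose $\mathbb P_x\Rightarrow\mathbb Q$. By (17), paths are $\mathbb Q$-a.s. unbounded. So $X_{\zeta_r}$ converges in law for some $r$, and by scaling for $r=1$.

Conversely, suppose that $X_{\zeta_1}$ converges in law. By scaling, each $X_{\zeta_r}$ has a limit law $\nu_r$, the dilate of $\nu_1$. By continuity, the process after $\zeta_r$ converges in law to $\mathbb P_{\nu_r}$. Choose $c>1$ such that $X_{\zeta_c}$ is $\mathbb P_{\nu_1}$-a.s. continuous. Then $X_{\zeta_c}$ has law $\nu_c$ under $\mathbb P_{\nu_1}$.

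We can therefore glue along the radii $c^{-k}$ as in Section 6, with (17) in place of Lemma 9. This gives a law $\mathbb Q$ on paths starting from $0$ such that $\mathbb P_{\nu_{c^{-k}}}\Rightarrow\mathbb Q$. A diagonal argument, (17) and (F) then give $\mathbb P_x\Rightarrow\mathbb Q$. ∎

## 9. Two planar examples

Take distinct unit vectors $e_0,e_1,\dots$ in $\mathbb R^2$ with $e_k\to e_0$, and let $\mathbb S=\{e_k:k\ge0\}$. We describe the log-radius $\xi$ and the direction in Lamperti time. The time change by the inverse of $\int e^{\alpha\xi}$ then produces $X$. In both examples $X$ is irreducible and $\{e_0\}$ is a balanced section.

**The one-dimensional test is not necessary: proof of Theorem 2(d).** Between jumps, $\xi$ is a Brownian motion with constant drift. There are two kinds of jump.

* From any direction, for each $k\ge1$, at rate $k^{-5/2}$ the direction becomes $e_k$ and $\xi$ jumps by $-k$.
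* From $e_k$ with $k\ge1$, at rate $1$ the direction returns to $e_0$. At that moment, with probability $1/\log(k+2)$, $\xi$ jumps by $+k$.

The stationary mass of $e_k$ is proportional to $k^{-5/2}$ for $k\ge1$. So the jumps have a finite first moment, and we choose the drift to make $m=0$. At successive $\{e_0\}$-marks, $\xi$ is then a centred random walk, so $X$ has infinite lifetime.

The processes from $e_k$ and $e_0$ can be coupled to have the same radial part, and directions within $|e_k-e_0|$, outside an event of probability at most $1/\log(k+2)$. Hence $X$ is Feller off the origin. The Brownian part makes it non-arithmetic.

Here $1+\int q_y\,d\Pi\asymp\sqrt y$ for $y\ge1$. The integral in (2) is therefore comparable to $\sum_{k\ge2}1/(k\log k)=\infty$.

However, for a start at $e_0$, each upward jump merely cancels the preceding downward jump. So $\xi$ never exceeds its drifted Brownian part. For the section $\{e_0\}$, the Lamperti duration of a cycle has an exponential moment, and hence $\mathbb E_{e_0}W^2<\infty$. Thus (H) holds, and $\mathbb P_x\Rightarrow\mathbb P_0$ by Theorem 2(a). ∎

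**Without the Feller property, the duration in $W$ cannot be omitted.** In direction $e_0$, let $\xi$ increase at unit speed. For each $k\ge1$, at rate $2^{-k}$, the direction switches to $e_k$. There $\xi$ is frozen for an exponential time of mean $\exp(2^k)$, after which the direction returns to $e_0$.

The radius is continuous, so all its overshoots vanish. For the section $\{e_0\}$ we have $m=1$, but
$$\mathbb E_{e_0}W\ge c\sum_k2^{-k}\,2^k=\infty.$$
So there is no entrance. A logarithmic moment of the kind introduced in [CC] is redundant on the half-line, but it is needed in higher dimensions.

## References

[A] G. Atkinson, Recurrence of co-cycles and random walks, *J. London Math. Soc.* 13 (1976).

[AN] K. B. Athreya, P. Ney, A new approach to the limit theory of recurrent Markov chains, *Trans. Amer. Math. Soc.* 245 (1978).

[BC] J. Bertoin, M. E. Caballero, Entrance from 0+ for increasing semi-stable Markov processes, *Bernoulli* 8 (2002).

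[BS] J. Bertoin, M. Savov, Some applications of duality for Lévy processes in a half-line, *Bull. London Math. Soc.* 43 (2011).

[BY] J. Bertoin, M. Yor, The entrance laws of self-similar Markov processes and exponential functionals of Lévy processes, *Potential Anal.* 17 (2002).

[C] Y. S. Chow, On moments of ladder height variables, *Adv. Appl. Math.* 7 (1986).

[CC] M. E. Caballero, L. Chaumont, Weak convergence of positive self-similar Markov processes and overshoots of Lévy processes, *Ann. Probab.* 34 (2006).

[CKPR] L. Chaumont, A. E. Kyprianou, J. C. Pardo, V. Rivero, Fluctuation theory and exit systems for positive self-similar Markov processes, *Ann. Probab.* 40 (2012).

[DDK] S. Dereich, L. Döring, A. E. Kyprianou, Real self-similar processes started from the origin, *Ann. Probab.* 45 (2017).

[DM] R. A. Doney, R. A. Maller, Stability of the overshoot for Lévy processes, *Ann. Probab.* 30 (2002).

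[JS] J. Jacod, A. N. Shiryaev, *Limit Theorems for Stochastic Processes*, 2nd ed., Springer, 2003.

[KRSY] A. E. Kyprianou, V. Rivero, B. Şengül, T. Yang, Entrance laws at the origin of self-similar Markov processes in high dimensions, *Trans. Amer. Math. Soc.* 373 (2020).

[L] J. Lamperti, Semi-stable Markov processes I, *Z. Wahrsch. Verw. Gebiete* 22 (1972).

[MT] S. P. Meyn, R. L. Tweedie, *Markov Chains and Stochastic Stability*, 2nd ed., Cambridge University Press, 2009.

[N] E. Nummelin, A splitting technique for Harris recurrent Markov chains, *Z. Wahrsch. Verw. Gebiete* 43 (1978).
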